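\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{parameters}{Parameter Relation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ph}{\mathsf{ph}}
\newcommand{\bits}{\mathsf{bits}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\Boot}{\mathsf{Boot}}
\newcommand{\Wash}{\mathsf{Wash}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

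\title{Constant-Noise LPN Is Hard\\ if Circular LWE Is Subexponentially Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce circular learning with errors (LWE) in dimension $n$ with polynomial modulus to standard learning parity with noise (LPN), at any constant noise rate, in dimension $2^{O(\sqrt n\log^3 n)}$. Circular LWE asks for an LWE secret given encryptions of its own bits. It is the problem behind lattice-based fully homomorphic encryption, and the best known algorithms for it take exponential time. A polynomial-time algorithm for LPN would solve it in time $2^{\tilde O(\sqrt n)}$. We obtain the following lower bounds for LPN in dimension $N$.
\begin{enumerate}
\item If circular LWE needs time $2^{n^\gamma}$ for some $\gamma>1/2$, then LPN with constant noise needs time
\[\exp\big((\log N)^{2\gamma-o(1)}\big).\]
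\item If circular LWE needs time $2^{\Omega(n)}$, then LPN with constant noise needs time
\[N^{\Omega(\log N/(\log\log N)^6)},\]
and LPN has no polynomial-time algorithm even at noise rate $2^{-(\log N)^{0.99}}$.
\end{enumerate}
To our knowledge, this is the first derivation of the standard LPN assumption from a lattice-type assumption. The reduction is classical, allows the LPN solver any number of samples within its running time, and is worst-case in the LWE secret and errors. It covers decision, search and refutation, works over every prime field, and extends to sparse LPN with sparsity $k$ subpolynomial in the dimension. It does use circularity: we do not obtain LPN from plain LWE.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A noisy linear system consists of a random public matrix $A$ and labels $y=As+e$, where $s$ is secret and $e$ is an error vector. Much of average-case complexity and post-quantum cryptography rests on two such systems. In \emph{learning parity with noise} (LPN) the arithmetic is modulo $2$ and a small fraction of the equations are wrong \cite{BFKL93}. In \emph{learning with errors} (LWE) the modulus $q$ is large and every equation is slightly wrong \cite{Reg09}. For either system one can pose three tasks.
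\begin{itemize}
\item[] \textbf{(Decision)} Tell noisy linear labels from uniformly random ones.
\item[] \textbf{(Search)} Find $s$.
\item[] \textbf{(Refutation)} Given random labels, certify that every $s$ violates many equations.
\end{itemize}

Bangachev, Bresler, Tiegel and Vaikuntanathan \cite{BBTV25} raised the question of whether one conjecture can account for the hardness of all such systems. They showed that dense LPN reduces to sparse LPN and that dense LWE reduces to sparse LWE. This leaves two separate starting points, one binary and one from lattices.

We connect the two. Our starting point is the version of LWE on which fully homomorphic encryption (FHE) is built, where the adversary also sees encryptions of the bits of the secret.

\begin{theorem}[Informal, see Theorem~\ref{thm:main} and Section~\ref{sec:parameters}]
Fix any noise rate $\eta\in(0,1/2)$. Circular LWE in dimension $n$, with a sufficiently large polynomial modulus, reduces in time $\poly(N)$ to standard LPN with noise rate $\eta$ in dimension
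\[N=2^{O(\sqrt n\,\log^3 n)}.\]
\end{theorem}

\subsection{LPN and Circular LWE}

\subsubsection{The Binary Setting}
In standard LPN the rows of $A$ and the secret are uniform in $\F_2^N$, and each label is flipped independently with a constant probability $\eta$. The best known algorithm takes time $2^{O(N/\log N)}$ \cite{BKW03}. The \emph{LPN assumption} says that there is no polynomial-time algorithm. Equivalently, random binary linear codes of polynomial length cannot be decoded efficiently from a constant fraction of random errors.

\subsubsection{The Setting of an Encrypted Secret}
LWE is supported by a reduction from worst-case lattice problems \cite{Reg09}, and it gives homomorphic encryption for circuits of any depth fixed in advance \cite{BV11,GSW13}. To evaluate arbitrary circuits one publishes an encryption of the secret key under itself and applies Gentry's bootstrapping \cite{Gen09}. The assumption that the key remains hidden is \emph{circular LWE}; see \cite{MV24} for a systematic account. We need only its search form. For a uniform secret, polynomial modulus and Gaussian errors of width $\Theta(\sqrt n)$, we know of no attack that runs in time $2^{o(n)}$, with or without the encrypted key.

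\subsubsection{What Was Known: Motivation}
Earlier reductions to LPN at useful noise rates start from other binary decoding problems. Brakerski, Lyubashevsky, Vaikuntanathan and Wichs \cite{BLVW19} reduce worst-case decoding of balanced codes at extremely low noise to LPN with noise $1/2-1/\poly(N)$. Yu and Zhang \cite{YZ21} reach constant noise and subexponential hardness. They assume that, for certain codes of subexponential length, the known worst-case decoding algorithms are optimal up to a polynomial. Aggarwal et al.\ \cite{AGN26} and Geier and Vasudevan \cite{GV26} reach inverse-polynomial noise, assuming that a decoding task and a dual distinguishing task are hard for the same code.

From lattices, \cite{YZ21} observe that LWE implies LPN over a large field, but with a noise rate tending to $1$. LWE also gives strong lower bounds for distribution-free learning \cite{KS09,Var26}, where the examples are highly structured. Neither gives uniform examples with a constant fraction of errors. This leaves the question:
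\begin{quote}\centering
\emph{Would an efficient algorithm for standard LPN have any consequence for lattice-based cryptography?}
\end{quote}

\subsection{Main Result: Hardness of Standard LPN}

We show that it would.

\begin{corollary}[LPN hardness]
Suppose circular LWE with polynomial modulus needs time $2^{n^\gamma}$ for some constant $\gamma>1/2$. Then for every constant noise rate, decision and search for LPN in dimension $N$ need time $\exp((\log N)^{2\gamma-o(1)})$. So does refutation of any constant fraction of violated equations.
\end{corollary}

Thus the quasi-polynomial LPN assumption (LPN A3) of \cite{BBTV25} follows from the circular form of their subexponential LWE assumption, once its exponent exceeds $1/2$. Every lower bound or construction that needs only polynomial hardness of constant-noise LPN now follows from this lattice-type assumption.

The proof gives more. The noise rate may tend to zero as fast as $2^{-(\log N)^\alpha}$, for any constant $\alpha<2-1/\gamma$. The field may be any prime field $\F_p$ with $\log p\le 2^{(\log N)^\alpha}$. The LWE secret, the errors and the encryptions of the secret may all be chosen adversarially. Only the public key must satisfy a mixing condition, which a random one does.

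\paragraph{What Is Not Proved.} Circular LWE is not known to follow from plain LWE or from worst-case lattice problems. Our lower bounds are quasi-polynomial, well below the conjectured complexity of LPN. They also do not reach the inverse-polynomial noise rates used for public-key encryption. Our assumption is incomparable to those of \cite{YZ21,AGN26,GV26}. Section~\ref{sec:limits} discusses these limits.

\subsection{Application to Sparse LPN}
In $k$-sparse LPN every row of $A$ has exactly $k$ ones \cite{Ale03}. Under the same assumption, $k$-sparse LPN with constant noise in dimension $M$ has no polynomial-time algorithm when
\[\exp((\log M)^c)\le k\le M/2\]
for a constant $c>1/(2\gamma)$; see Corollary~\ref{cor:sparse}. Together with \cite{BBTV25}, a single assumption therefore gives superpolynomial hardness, in suitable parameter ranges, for dense and sparse LWE and for dense and sparse LPN.

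\section{Overview of Our Reduction}

Throughout this section the target field is $\F_2$.

\subsection{The High-Level Approach: Linearizing Decryption}
Let $\beta\in\{0,1\}^h$ be the bits of the LWE secret, so $h=\tilde O(n)$. Decrypting a ciphertext $c$ means computing a weighted sum of the $\beta_i$ modulo $q$ and rounding it. A sum of $h$ random bounded terms typically takes only about $\sqrt h$ values, and a function of so few values can be interpolated in low degree. This lets us compute from $c$ a random polynomial $Z_c$ over $\F_2$, of degree $d=\tilde O(\sqrt n)$, with
\[Z_c(\beta)=\text{the plaintext of }c\quad\text{with probability at least }1-\eta.\]
Let $\sigma$ list the monomials of degree at most $d$ in $\beta$. It has length $N=2^{\tilde O(\sqrt n)}$. Each encryption of zero now gives a linear equation in $\sigma$ that is usually correct.

This step follows familiar lines. Linearization is due to Arora and Ge \cite{AG11}. Probabilistic polynomials go back to Razborov and Smolensky \cite{Raz87,Smo87}, and square-root degree constructions by concentration and interpolation appear in \cite{AW15}. Low-degree approximation has been used to relate simple weak pseudorandom functions to structured forms of LPN \cite{BCG21}. Brakerski \cite{Bra13} showed that a scheme whose decryption is itself noisy linear cannot evaluate majority homomorphically and remain secure.

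\subsection{Prior Approaches and Challenges}
An LPN solver expects uniform coefficient vectors and errors independent of them. The equations above have neither property. The coefficient vector of $Z_c$ has $N$ coordinates but only $\poly(n)$ bits of entropy.

The standard remedy is code smoothing \cite{BLVW19,YZ21}, which adds equations together. By the entropy count we would need $N/\poly(n)$ summands, and the accumulated errors would destroy the signal. Switching the modulus directly to $2$ does give uniform coefficients. However, it leaves a correlation that is exponentially small in the number of nonzero coordinates of the secret. We need to add $N$ bits of entropy to an equation while paying for only \emph{one} error.

\subsection{A Toy Reduction with an Encryption Box}
Suppose we had a box that takes a polynomial $X$ and returns a fresh encryption $c$ of the bit $X(\beta)$. Choose $X$ uniformly among all polynomials of degree at most $d$, query the box, and output the equation
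\[(X-Z_c)(\beta)=0.\]
It is wrong exactly when $Z_c$ fails to decrypt $c$, which happens with probability at most $\eta$.

The equation also has the right distribution. Because the constant term of $X$ is uniform, the bit $X(\beta)$ is independent of the other coefficients of $X$. A fresh ciphertext depends on $X$ only through that bit. So those coefficients are a one-time pad for the coefficients of $Z_c$, and they are independent of the error too. The output is \emph{exactly} an LPN sample with secret $\sigma$. This masking step is the new ingredient of our reduction.

\subsection{Building the Box}
Circular LWE supplies encryptions of the bits of $\beta$. With them we evaluate $X$ homomorphically, using bootstrapping with polynomial error \cite{GSW13,BV14,AP14,DM15,CGGI20}. The resulting ciphertext is not fresh, since it is a deterministic function of $X$. The sanitization method of Ducas and Stehl\'e \cite{DS16} removes this dependence up to an exponentially small statistical distance, even for someone who knows the secret. We give short proofs of both tools in the form we need.

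Circularity enters at one place. If the box encrypted under a second key, then $Z_c$ would be a polynomial in the bits of that key and would need a mask of its own. Using the same key lets a single mask do both jobs.

\subsection{Organization}
Section~\ref{sec:background} gives definitions and Section~\ref{sec:contributions} states the results. The reduction is proved in Section~\ref{sec:reduction}, instantiated in Section~\ref{sec:parameters}, and applied to sparse LPN in Section~\ref{sec:sparse}.

\section{Background on LPN and Circular LWE}\label{sec:background}

Logarithms are base $2$ unless written $\ln$. For $u\in\Z_q$, we write $|u|$ for the distance from $u$ to $0$ modulo $q$, and define $\|\cdot\|_\infty$ accordingly. Distance between distributions means total variation distance. Algorithms may sample uniformly from an interval of integers; doing so with fair coins adds an arbitrarily small error.

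\subsection{Learning Parity with Noise}
Let $p$ be prime and $0\le\eta\le1-1/p$. The distribution $\Err(\eta)$ on $\F_p$ is $0$ with probability $1-\eta$, and is otherwise uniform on $\F_p^\times$. An \emph{LPN sample} with secret $z\in\F_p^N$ and noise rate $\eta$ is a pair $(a,\ip{a,z}+e)$, where $a$ is uniform in $\F_p^N$ and $e\sim\Err(\eta)$ is independent of $a$. We write $\LPN_p(N,m,\eta)$ for $m$ independent samples that share a uniformly random secret.

Keeping a label with probability $\xi$, and otherwise replacing it by a uniform element, changes the noise rate as follows:
\begin{equation}\label{eq:addnoise}
\tau\ \longmapsto\ \xi\tau+(1-\xi)(1-1/p).
\end{equation}
This operation preserves uniform samples. Hence raising the noise rate can only make LPN harder, and we assume $\eta\le1/4$ from now on.

\subsection{The Three Tasks}
\begin{definition}
An algorithm solves \emph{decision} with advantage $\eps$ if its acceptance probabilities on $\LPN_p(N,m,\eta)$ and on $m$ uniform elements of $\F_p^N\times\F_p$ differ by at least $\eps$. It solves \emph{search} with probability $\eps$ if it outputs the secret with probability at least $\eps$. It solves \emph{$\delta$-refutation} if it reports ``unsatisfiable'' with probability at least $1/2$ on uniform samples, and never does so when some vector violates at most $\delta m$ of the equations.
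\end{definition}

\subsection{Circular LWE}
Fix integers $n\ge2$, $q$ and $B\ge1$, and put
\[\ell=\lceil\log q\rceil,\qquad h=n\ell.\]
For $s\in\Z_q^n$, let $\beta\in\{0,1\}^h$ list the binary digits of its coordinates, and let $t=(-s,1)\in\Z_q^{n+1}$. The \emph{phase} of $c\in\Z_q^{n+1}$ is $\ph(c)=\ip{c,t}$. An \emph{LWE sample} with error distribution $\chi$ is a vector $(a,\ip{a,s}+e)$ with $a$ uniform and $e\sim\chi$. Its phase is $e$.

Let $G\in\Z_q^{(n+1)\ell\times(n+1)}$ be the matrix whose rows are $2^r$ times the standard basis vectors, for $0\le r<\ell$. Binary expansion gives a vector $\bits(c)\in\{0,1\}^{(n+1)\ell}$ with $\bits(c)^\top G=c^\top$.

\begin{definition}[Bootstrapping key]\label{def:key}
A \emph{bootstrapping key} for $s$ with error $B$ consists of matrices $P\in\Z_q^{2h\times(n+1)}$ and $H_1,\dots,H_h\in\Z_q^{(n+1)\ell\times(n+1)}$ such that
\[\|Pt\|_\infty\le B\qquad\text{and}\qquad\|H_it-\beta_iGt\|_\infty\le B\quad\text{for all }i.\]
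Let $A$ be the first $n$ columns of $P$. The key is \emph{smooth} if, for uniform $\omega\in\{0,1\}^{2h}$, the vector $A^\top\omega$ is within distance $1/8$ of uniform on $\Z_q^n$.
\end{definition}

Here $P$ is a Regev public key \cite{Reg09}, and $H_i$ is a Gentry--Sahai--Waters encryption of $\beta_i$ \cite{GSW13}.

\begin{definition}[Circular LWE]
Draw $s$ from a distribution $\mathcal S$. Let all rows of $P$ and of the matrices $H_i-\beta_iG$ be independent LWE samples with secret $s$ and error distribution $\chi$. Given $(P,H_1,\dots,H_h)$, find $s$.
\end{definition}

\paragraph{Our Hardness Assumptions.} Call a family $(q,B,\mathcal S,\chi)$, indexed by $n$, \emph{admissible} if
\[100h^2B\le q\le\poly(n)\qquad\text{and}\qquad\Pr_{e\sim\chi}[|e|>B]\le n^{-\omega(1)}.\]
For example, take $q=n^4$, $B=n$, a uniform secret, and discrete Gaussian errors of width $\Theta(\sqrt n)$. Each assumption below asserts that there is an admissible family for which, for all large $n$, no circuit of the stated size solves circular LWE with probability $1/2$.
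\begin{itemize}
\item[] \textbf{(Circ A1)} \emph{Exponential hardness:} size $2^{cn}$, for some constant $c>0$.
\item[] \textbf{(Circ A2)} \emph{Subexponential hardness:} size $2^{n^\gamma}$, for some constant $\gamma\in(1/2,1)$.
\end{itemize}

\begin{lemma}\label{lem:smooth}
For an admissible family, a circular LWE instance is a smooth bootstrapping key with error $B$, with probability $1-o(1)$.
\end{lemma}
\begin{proof}
There are $\poly(n)$ errors, so all of them are at most $B$ with probability $1-o(1)$. For $\omega\neq\omega'$, the vector $\omega-\omega'$ has an entry $\pm1$, so $A^\top(\omega-\omega')$ is uniform. Thus $\omega\mapsto A^\top\omega$ is a universal hash family. By the leftover hash lemma \cite{HILL99}, the expected distance of $A^\top\omega$ from uniform is at most $\frac12\sqrt{q^n/2^{2h}}\le\frac12 2^{-h/2}$. Markov's inequality completes the proof.
\end{proof}

\begin{remark}[Quadratic keys]
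Schemes in the style of \cite{Bra12} instead publish vectors whose phases are within $B$ of $2^r\beta_i\beta_j$, for all $i,j$ and $r<\ell$. Each entry of $\beta_iGt$ is a sum of at most $\ell^2$ such values. So these vectors and a public key give a bootstrapping key with error $\ell^2B$, and our results apply to them as well.
\end{remark}

\section{Our Contributions}\label{sec:contributions}

\subsection{Main Reduction}
\begin{parameters}\label{par}
Let $n,q,B,\ell,h$ be as above, let $p$ be prime, and let $0<\eta\le1/4$. Put
\[b=\lceil\log p\rceil,\qquad R=\Big\lceil\sqrt{2h\ln(2\ell b/\eta)}\Big\rceil,\qquad d=2R\ell.\]
We require $q\ge100h^2B$ and $N\ge h^d$.
\end{parameters}
In particular $n$, $q$ and $2^d$ are all at most $N$.

\begin{theorem}\label{thm:main}
Assume Parameter Relation~\ref{par}. Suppose an algorithm $\mathcal A$ runs in time $T\ge m$ and solves decision for $\LPN_p(N,m,\eta)$ with advantage $\eps$. Then there is an algorithm running in time $\poly(N,T,1/\eps,\log p)$ with the following guarantee. For every $s\in\Z_q^n$ and every smooth bootstrapping key for $s$ with error $B$, it outputs $s$ from the key with probability at least $1-2^{-n}$.
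\end{theorem}

The reduction uses $\mathcal A$ as a black box, so the theorem also holds for circuits and for quantum algorithms. Its core is a procedure that turns a bootstrapping key into an unlimited supply of LPN samples.

Let $\sigma\in\{0,1\}^N$ list the products $\prod_{i\in S}\beta_i$ over all nonempty $S\subseteq[h]$ with $|S|\le d$, padded with zeros. There are at most $h^d$ such sets. We list the singletons first, so that $\sigma_i=\beta_i$ for $i\le h$.

\begin{theorem}\label{thm:sampler}
Assume Parameter Relation~\ref{par}. Given a smooth bootstrapping key for $s$ with error $B$ and an integer $\kappa\ge1$, Algorithm~\ref{alg:sampler} runs in time $\poly(N,\kappa,\log p)$. Its output is within distance $b2^{-\kappa}$ of an LPN sample over $\F_p$ with secret $\sigma$ and noise rate $\tau$. Here $\tau\le\eta$ depends only on $s$, the key and the parameters.
\end{theorem}

\subsection{Implied Hardness}
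The table gives lower bounds on $T/\eps$ for the decision problem. We write
\[\Lambda=\log(2b/\eta),\]
which is a constant for binary LPN with constant noise. The proofs are in Corollaries~\ref{cor:dense} and~\ref{cor:sparse}.

\begin{center}\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|>{\centering\arraybackslash}m{6.6cm}|c|}
\hline
Assumption & Problem & Lower bound\\ \hline\hline
(Circ A2) & LPN over $\F_2$, constant noise & $\exp\big((\log N)^{2\gamma-o(1)}\big)$\\ \hline
(Circ A2) & LPN over $\F_p$, $\Lambda=O((\log N)^\alpha)$, $0\le\alpha<2-1/\gamma$ & $\exp\big((\log N)^{\gamma(2-\alpha)-o(1)}\big)$\\ \hline
(Circ A1) & LPN over $\F_p$, $\Lambda=o\big(\log N/(\log\log N)^6\big)$ & $\exp\Big(\Omega\big(\frac{\log^2N}{\Lambda(\log\log N)^6}\big)\Big)$\\ \hline
(Circ A2) & $k$-sparse LPN over $\F_2$, constant noise, $\exp((\log M)^c)\le k\le M/2$, $c>1/(2\gamma)$ & $\exp\big((\log k)^{2\gamma-o(1)}\big)$\\ \hline
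\end{tabular}
\end{center}

\subsection{Limits of the Results}\label{sec:limits}

\paragraph{The Dimension.} The factor $\sqrt n$ in $\log N$ comes from the degree of $Z_c$. For a suitable vector $c$, decryption restricted to secrets in $\{0,1\}^n$ is the majority function, whose probabilistic degree over $\F_2$ is $\Omega(\sqrt n)$ \cite{Smo93}. So Lemma~\ref{lem:linear} is optimal up to logarithmic factors at constant error. Any encryption scheme that provides analogues of Lemmas~\ref{lem:eval} and~\ref{lem:wash}, and has a smaller linearization, would give stronger bounds by the same proof.

\paragraph{The Noise Rate.} At $\eta=1/N$, Gaussian elimination solves LPN in polynomial time. Parameter Relation~\ref{par} then forces $N\ge2^n$, so our reduction gives no attack on circular LWE by itself.

\paragraph{Circularity.} Semantic security does not imply circular security in general \cite{GKW17}, so a generic argument cannot remove our extra assumption.

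\begin{problem}
Derive constant-noise LPN from plain LWE, or derive subexponential hardness of LPN from circular LWE.
\end{problem}
The question of \cite{BBTV25} on sparse LPN with few samples also remains open.

\section{Full Reduction from Circular LWE to LPN}\label{sec:reduction}

Fix $s$ and a smooth bootstrapping key for it. Put
\[E_0=(n+1)\ell B,\qquad E_1=hE_0,\qquad E=E_1+2hB,\qquad\Delta=\lfloor q/4\rfloor.\]
Since $n,\ell\ge2$, we have $E=h(h+\ell+2)B\le2h^2B\le q/50$. Therefore
\begin{equation}\label{eq:margin}
5E<\Delta/2.
\end{equation}
We call $c\in\Z_q^{n+1}$ a \emph{ciphertext of} $\mu\in\{0,1\}$ if $|\ph(c)-\mu\Delta|\le E_1$. One example is $(0,\dots,0,\mu\Delta)$. Define $D:\Z_q\to\{0,1\}$ by $D(u)=1$ if and only if $|u-\Delta|<\Delta/2$. Then $D(u)=\mu$ whenever $|u-\mu\Delta|<\Delta/2$.

The phase is an affine function of the bits of the secret:
\begin{equation}\label{eq:affine}
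\ph(c)=g_0+\sum_{i=1}^hg_i\beta_i\pmod q.
\end{equation}
Here $g_0=c_{n+1}$, and $g_i=-2^rc_j$ when $\beta_i$ is digit $r$ of $s_j$. These coefficients can be computed from $c$ alone.

\subsection{Computing on the Encrypted Secret}
This subsection is standard; compare \cite{AP14,DM15,CGGI20}.

\begin{lemma}[Bootstrapping]\label{lem:boot}
Given the key, any $c\in\Z_q^{n+1}$ and any table $F:\Z_q\to\Z_q$, one can compute deterministically, in time $\poly(n,q)$, a vector $\Boot_F(c)$ whose phase is within $E_1$ of $F(\ph(c))$.
\end{lemma}
\begin{proof}
For vectors $c^0,c^1$ define $\Sel_i(c^0,c^1)=c^0+H_i^\top\bits(c^1-c^0)$. By Definition~\ref{def:key}, its phase is within $E_0$ of
\[\ph(c^0)+\beta_i\,\ph(c^1-c^0)=\ph(c^{\beta_i}).\]
For every $u\in\Z_q$ set $v_{h+1}(u)=(0,\dots,0,F(u))$. Then, for $i=h,\dots,1$ and every $u$, set
\[v_i(u)=\Sel_i\big(v_{i+1}(u),\,v_{i+1}(u+g_i)\big).\]
By downward induction, the phase of $v_i(u)$ is within $(h-i+1)E_0$ of $F(u+\sum_{j\ge i}g_j\beta_j)$. By \eqref{eq:affine} we may output $v_1(g_0)$.
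\end{proof}

\begin{lemma}[Evaluation]\label{lem:eval}
Given the key and a Boolean circuit $C$ on $h$ inputs, one can compute deterministically a ciphertext of $C(\beta)$ in time $\poly(|C|,n,q)$.
\end{lemma}
\begin{proof}
The vector $\Sel_i(0,(0,\dots,0,\Delta))$ is a ciphertext of $\beta_i$, and we have ciphertexts of the constants. It remains to evaluate a NAND gate. If $c,c'$ are ciphertexts of $\mu,\mu'$, then $\ph(c+c')$ is within $2E_1<\Delta/2$ of $(\mu+\mu')\Delta$. Let $F(u)=0$ if $|u-2\Delta|<\Delta/2$, and $F(u)=\Delta$ otherwise. The points $0,\Delta,2\Delta$ are pairwise at distance at least $\Delta$. So $\Boot_F(c+c')$ is a ciphertext of $1-\mu\mu'$.
\end{proof}

\subsection{Sanitizing Ciphertexts}
Following \cite{DS16}, we alternate re-randomization and bootstrapping. Draw $\omega\in\{0,1\}^{2h}$ and $\nu\in\{-4E,\dots,4E\}$ uniformly and independently, and set
\[c^+=c+P^\top\omega+(0,\dots,0,\nu),\qquad\Wash(c)=\Boot_{\Delta\cdot D}(c^+).\]
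Write $\Wash^\kappa$ for $\kappa$ successive applications with independent randomness. Let $\mathcal C_\mu$ be the distribution of $\Wash^\kappa(0,\dots,0,\mu\Delta)$.

\begin{lemma}[Sanitization]\label{lem:wash}
If $c$ is a ciphertext of $\mu$, then $\Wash^\kappa(c)$ is always a ciphertext of $\mu$, and its distribution is within distance $2^{-\kappa}$ of $\mathcal C_\mu$.
\end{lemma}
\begin{proof}
We have $\ph(c^+)=\mu\Delta+\delta_\omega+\nu$, where $\delta_\omega$ depends only on $c$ and $\omega$, and $|\delta_\omega|\le E_1+2hB=E$. By \eqref{eq:margin}, $D(\ph(c^+))=\mu$. Lemma~\ref{lem:boot} then shows that $\Wash(c)$ is a ciphertext of $\mu$.

For fixed $s$, a vector is determined by its first $n$ coordinates and its phase. If $a$ denotes the first $n$ coordinates of $c$, then $c^+$ corresponds to the pair
\[(a+A^\top\omega,\ \mu\Delta+\delta_\omega+\nu).\]
For each fixed $\omega$, deleting $\delta_\omega$ changes the distribution of this pair by at most $E/(8E+1)<1/8$. After the deletion the two components are independent. By smoothness, replacing the first by a uniform vector costs at most another $1/8$. So $c^+$ is within $1/4$ of a distribution that depends on $c$ only through $\mu$.

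Consequently $\Wash(c)$ and $\Wash(c')$ are within distance $1/2$ for any two ciphertexts $c,c'$ of $\mu$. Couple the chains started at $c$ and at $(0,\dots,0,\mu\Delta)$ so that at each step they meet with probability at least $1/2$, and stay together once they have met. After $\kappa$ steps they differ with probability at most $2^{-\kappa}$.
\end{proof}

\subsection{Linearizing Decryption}

\begin{lemma}[Linearization]\label{lem:linear}
There is a randomized algorithm that, given $c\in\Z_q^{n+1}$, runs in time $\poly(N,\log p)$ and outputs a multilinear polynomial $Z_c\in\F_p[Y_1,\dots,Y_h]$ of degree at most $d$. For every $s$ and $c$,
\[\Pr\big[Z_c(\beta)\neq D(\ph(c))\big]\le\eta/b.\]
\end{lemma}
\begin{proof}
\textbf{Random signed digits.} Take $g_0,\dots,g_h$ from \eqref{eq:affine}. For each $i\in[h]$, draw $\rho_i$ uniformly and independently from $\{0,\dots,q-1\}$, and let $\rho_i'=(\rho_i+g_i)\bmod q$. Let $\delta_{i,r}\in\{-1,0,1\}$ be binary digit $r$ of $\rho_i'$ minus binary digit $r$ of $\rho_i$. Then $\sum_{r<\ell}2^r\delta_{i,r}\equiv g_i\pmod q$. Hence the integer linear forms $z_r(Y)=\sum_i\delta_{i,r}Y_i$ satisfy
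\[\ph(c)=g_0+\sum_{r<\ell}2^rz_r(\beta)\pmod q.\]
Both $\rho_i$ and $\rho_i'$ are uniform, so each $\delta_{i,r}$ has mean zero. For fixed $r$ these variables are independent. Hoeffding's inequality and a union bound give
\begin{equation}\label{eq:window}
\Pr\Big[\max_r|z_r(\beta)|>R\Big]\le2\ell\,e^{-R^2/(2h)}\le\eta/b,
\end{equation}
where the absolute value is the usual one on $\Z$.

\textbf{Interpolation.} Define $f(w)=D(g_0+\sum_r2^rw_r)$ for $w\in\{-R,\dots,R\}^\ell$. Newton's interpolation formula, applied in each variable, gives on this box
\[f(w)=\sum_{j\in\{0,\dots,2R\}^\ell}\lambda_j\prod_{r<\ell}\binom{w_r+R}{j_r}.\]
The $\lambda_j$ are iterated differences of $f$, so they are integers of absolute value at most $2^d$. Substitute $w_r=z_r(Y)$ into the right-hand side, reading $\binom{x}{j}$ as the polynomial $x(x-1)\cdots(x-j+1)/j!$. This gives a rational polynomial $Q(Y)$ of degree at most $2R\ell=d$ that takes integer values on $\{0,1\}^h$.

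Replacing $Y_i^2$ by $Y_i$ makes $Q$ multilinear without raising its degree or changing these values. By M\"obius inversion, the coefficient of $\prod_{i\in S}Y_i$ is then
\[\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}Q(\mathbf 1_{S'}),\]
which is an integer. Let $Z_c$ be the reduction of this polynomial modulo $p$. Outside the event in \eqref{eq:window}, $Z_c(\beta)=D(\ph(c))$.

\textbf{Running time.} There are $(2R+1)^\ell\le2^d\le N$ numbers $\lambda_j$. We evaluate $Q$ at the at most $N+1$ points of Hamming weight at most $d$. Each coefficient is a signed sum of at most $2^d$ of these values. All integers involved have $\poly(h,d)$ bits.
\end{proof}

\subsection{Masking: Proof of Theorem~\ref{thm:sampler}}
We identify a multilinear polynomial $Z$ of degree at most $d$ with a pair $(Z_0,Z')\in\F_p\times\F_p^N$. Here $Z_0$ is its constant term and $Z'$ lists its other coefficients, padded with zeros. Thus $Z(\beta)=Z_0+\ip{Z',\sigma}$.

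\begin{algo}[Sampling an LPN equation]\label{alg:sampler}
\emph{Input:} a bootstrapping key and $\kappa$.
\begin{enumerate}
\item Draw $X_0\in\F_p$ and $X'\in\F_p^N$ uniformly. Let $\mu_0,\dots,\mu_{b-1}$ denote the binary digits of the unknown value $\mu=X_0+\ip{X',\sigma}$, viewed in $\{0,\dots,p-1\}$.
\item For each $j$, use Lemma~\ref{lem:eval} to compute a ciphertext of $\mu_j$. Apply $\Wash^\kappa$ to it, and call the result $c_j$.
\item Use Lemma~\ref{lem:linear}, independently for each $j$, to compute $Z=\sum_j2^jZ_{c_j}$.
\item Put $a=X'-Z'$ and $y=Z_0-X_0$. Draw $\lambda\in\F_p^\times$ uniformly and output $(\lambda a,\lambda y)$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
With $(X_0,X')$ hard-wired, each $\mu_j$ is computed from $\beta$ by a circuit of size $\poly(N,\log p)$. The running time follows from the lemmas above.

Consider an \emph{ideal} experiment in which Step~2 instead draws $c_j\sim\mathcal C_{\mu_j}$, independently for each $j$. For each fixed $(X_0,X')$, Lemma~\ref{lem:wash} shows that this changes the distribution of $(c_0,\dots,c_{b-1})$ by at most $b2^{-\kappa}$. It therefore suffices to show that the ideal output is exactly an LPN sample.

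Since $X_0$ is uniform and independent of $X'$, the value $\mu$ is uniform and independent of $X'$. In the ideal experiment, $Z$ is generated from $\mu$ using fresh randomness. So the pair $(\mu,Z)$ is independent of $X'$. It follows that $a=X'-Z'$ is uniform and independent of $(\mu,Z)$.

The error of the equation is
\[e:=y-\ip{a,\sigma}=\big(Z_0+\ip{Z',\sigma}\big)-\big(X_0+\ip{X',\sigma}\big)=Z(\beta)-\mu.\]
This is a function of $(\mu,Z)$, so it is independent of $a$. Each $c_j$ is a ciphertext of $\mu_j$, so $D(\ph(c_j))=\mu_j$. By Lemma~\ref{lem:linear} and a union bound, with probability at least $1-\eta$ we have $Z_{c_j}(\beta)=\mu_j$ for every $j$, and then $e=0$. Hence $\tau:=\Pr[e\ne0]\le\eta$.

Finally, $\lambda a$ is uniform and independent of $(\lambda,e)$, and $\lambda e\sim\Err(\tau)$. So $(\lambda a,\lambda y)$ is an LPN sample with secret $\sigma$ and noise rate $\tau$.
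\end{proof}

\subsection{Decision, Search, and Refutation}

\paragraph{Decision.} We recover $\beta$ one bit at a time by the usual search-to-decision argument \cite{BFKL93,Reg09}. The rate $\tau$ is unknown, so we try several amounts of added noise.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\kappa=\lceil\log(16mb/\eps)\rceil$. For $i\in[h]$ and $\xi\in[0,1]$, consider the following experiment.
\begin{enumerate}
\item Run Algorithm~\ref{alg:sampler} independently $m$ times.
\item In each sample, replace coordinate $i$ of the coefficient vector by a fresh uniform element, leaving the label unchanged.
\item Independently in each sample, replace the label by a uniform element with probability $1-\xi$.
\item Draw one uniform $z\in\F_p^N$. Replace each sample $(a,y)$ by $(a,y+\ip{a,z})$, and run $\mathcal A$.
\end{enumerate}
Let $\pi_{i,\xi}$ be the probability that $\mathcal A$ accepts. Let $\pi_0$ be its acceptance probability on uniform samples. By Theorem~\ref{thm:sampler}, replacing Step~1 by exact LPN samples with secret $\sigma$ and rate $\tau$ changes $\pi_{i,\xi}$ by at most $\eps/16$. We analyze the experiment after this replacement.

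Suppose $\beta_i=1$. Then $\sigma_i=1$, and each label contains the discarded coordinate as a summand. That coordinate is uniform and independent of the new coefficient vector and of the error. So the samples are uniform, and $|\pi_{i,\xi}-\pi_0|\le\eps/16$ for every $\xi$.

Suppose $\beta_i=0$. Then Step~2 does not change the distribution. Since $\tau\le\eta<1-1/p$, there is a $\xi^*\in[0,1]$ for which \eqref{eq:addnoise} equals $\eta$. At $\xi=\xi^*$ the input to $\mathcal A$ is exactly $\LPN_p(N,m,\eta)$, with the uniform secret $\sigma+z$. Changing $\xi$ by at most $\eps/(16m)$ changes this input by distance at most $\eps/16$. So any grid in $[0,1]$ of that spacing contains a point $\xi$ with $|\pi_{i,\xi}-\pi_0|\ge7\eps/8$.

Estimate $\pi_0$, and $\pi_{i,\xi}$ for every $i$ and every grid point, to within $\eps/8$. By Hoeffding's inequality, $\poly(h,m,1/\eps)$ trials make all estimates correct with probability at least $1-2^{-n}$. Declare $\beta_i=0$ exactly when the estimate of some $\pi_{i,\xi}$ differs from that of $\pi_0$ by more than $\eps/2$. The estimated gaps are all at most $5\eps/16$ when $\beta_i=1$, and one of them is at least $5\eps/8$ when $\beta_i=0$. Thus we recover $\beta$, and hence $s$.
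\end{proof}

\paragraph{Search.} Suppose an algorithm finds the secret with probability $\eps$. Test its answer on $O(\log(2/\eps))$ further samples, and accept if it satisfies at least $5/8$ of them. The true secret satisfies each sample with probability at least $3/4$. Any fixed vector satisfies a uniform sample with probability at most $1/2$. This solves decision with advantage at least $\eps/2$.

\paragraph{Refutation.} Take $\eta=\delta/8$. By Markov's inequality, the secret violates more than $\delta m$ equations with probability at most $1/8$. So a $\delta$-refutation algorithm solves decision with advantage at least $3/8$.

Theorem~\ref{thm:main} therefore applies to all three tasks.

\section{Parameter Instantiations}\label{sec:parameters}

Fix an admissible family, and recall that $\Lambda=\log(2b/\eta)\ge3$. Then $\ell=O(\log n)$, $h=O(n\log n)$ and $\ln(2\ell b/\eta)=O(\Lambda\log n)$. Hence $d=O(\sqrt{n\Lambda}\log^2n)$. So there is a constant $C\ge1$ such that, for large $n$, Parameter Relation~\ref{par} holds whenever
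\begin{equation}\label{eq:dimension}
\log N\ge C\sqrt{n\Lambda}\,\log^3n.
\end{equation}
For constant $\Lambda$, this is the dimension stated in the introduction.

\begin{corollary}\label{cor:dense}
Suppose a circuit of size $T$ solves decision for $\LPN_p(N,m,\eta)$ with advantage $\eps$, where $m\le T$. The following hold for all large $N$.
\begin{enumerate}
\item Under (Circ A2), if $\Lambda=O((\log N)^\alpha)$ for a constant $0\le\alpha<2-1/\gamma$, then
\[T/\eps\ge\exp\big((\log N)^{\gamma(2-\alpha)-o(1)}\big).\]
\item Under (Circ A1), if $\Lambda=o(\log N/(\log\log N)^6)$, then
\[T/\eps\ge\exp\Big(\Omega\Big(\frac{\log^2N}{\Lambda(\log\log N)^6}\Big)\Big).\]
\end{enumerate}
Both bounds are superpolynomial in $N$.
\end{corollary}
\begin{proof}
Choose
\[n=\Big\lfloor\frac{\log^2N}{64C^2\Lambda(\log\log N)^6}\Big\rfloor.\]
In both cases $n\to\infty$. Also $\log n\le2\log\log N$, so \eqref{eq:dimension} holds, and $\log p\le2^\Lambda\le N$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:smooth}, a circuit of size $(NT/\eps)^{O(1)}$ solves circular LWE in dimension $n$ with probability $1-o(1)$.

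In the first case, $n^\gamma\ge(\log N)^{\gamma(2-\alpha)-o(1)}=\omega(\log N)$. So (Circ A2) gives $T/\eps\ge2^{\Omega(n^\gamma)}$. In the second case, $n=\omega(\log N)$, and (Circ A1) gives $T/\eps\ge2^{\Omega(n)}$.
\end{proof}

\section{Hardness of Sparse LPN}\label{sec:sparse}

In $k$-sparse LPN in dimension $M$, the field is $\F_2$, the secret is uniform, and each coefficient vector is uniform among vectors of Hamming weight $k$. Dense-to-sparse reductions are given in \cite{JLS24,BBTV25}. In our range of $k$, a simple variant of the reduction of Jain, Lin and Saha \cite{JLS24} suffices. We include it for completeness.

\begin{proposition}\label{prop:sparse}
Let $k\le M/2$ and $m'=2m(2k+1)$. Suppose an algorithm solves decision for $k$-sparse LPN in dimension $M$, with $m$ samples and noise rate $\eta$, with advantage $\eps$. Then, with $\poly(M,m)$ extra time, one can solve decision for $\LPN_2(k,m',\eta)$ with advantage $\eps/2-2m'2^{-k}$.
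\end{proposition}
\begin{proof}
Draw $\Gamma\in\F_2^{M\times k}$ and $z\in\F_2^M$ uniformly. For each input sample $(a,y)$, draw a uniform set $U\subseteq[M]$ of size $2k$. Abort if the rows of $\Gamma$ indexed by $U$ have rank less than $k$. Otherwise, use Gaussian elimination to draw $v$ uniformly among the vectors supported in $U$ that satisfy $\Gamma^\top v=a$. Keep the sample $(v,y+\ip{v,z})$ if $v$ has weight exactly $k$. If at least $m$ samples are kept, run the sparse algorithm on the first $m$. Otherwise reject.

An abort occurs with probability at most $m'2^{-k}$. When the rank is full, a uniform $a$ gives a uniform $v\in\F_2^U$, independent of the error. If the dense secret is $x$, the new label is $\ip{v,\Gamma x+z}+e$, and $\Gamma x+z$ is uniform. Uniform labels remain uniform. So, under either hypothesis, the procedure is within distance $m'2^{-k}$ of one that never aborts, draws $v$ uniformly from $\F_2^U$, and labels it in this way.

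In that procedure the kept samples have exactly the sparse distribution, independently of how many are kept. Each sample is kept with probability at least $1/(2k+1)$. By Markov's inequality applied to the number of attempts needed, at least $m$ samples are kept with probability at least $1/2$. This probability is the same under both hypotheses, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:sparse}
Assume (Circ A2), and fix constants $\eta>0$ and $c>1/(2\gamma)$. Let $\exp((\log M)^c)\le k\le M/2$. Every circuit of size $T\ge m$ that solves decision for $k$-sparse LPN in dimension $M$ with advantage $\eps$ satisfies
\[T/\eps\ge\exp\big((\log k)^{2\gamma-o(1)}\big)=M^{\omega(1)}.\]
\end{corollary}
\begin{proof}
We may assume $T/\eps\le\exp(\log^2k)$, so that $2m'2^{-k}\le\eps/4$ for large $M$. Apply Proposition~\ref{prop:sparse}, and then part~1 of Corollary~\ref{cor:dense} with $N=k$ and $\alpha=0$. This gives
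\[(MT/\eps)^{O(1)}\ge\exp\big((\log k)^{2\gamma-o(1)}\big).\]
Since $2\gamma c>1$, the right-hand side is $M^{\omega(1)}$, and the factor $M^{O(1)}$ can be absorbed.
\end{proof}

\end{document}
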